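\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\dd}{\mathrm{d}}

\title{Approximating Optimal Auctions with Finite Menus:\\
Tight Error Bounds and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many lotteries a seller of $n$ goods must offer to an additive
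buyer to come within $\varepsilon$ of the optimal revenue. For every fixed
$n\geq2$, the worst-case number is $\Theta(\varepsilon^{-n})$, both for additive
error with bounded values and for relative error with independent unbounded
values. The lower bound holds for independent and identically distributed values.
For two goods with bounded values, this closes the gap between the
$O(\varepsilon^{-4})$ bound of Hart and Nisan and the
$\Omega(\varepsilon^{-1/4})$ bound of Gonczarowski. The upper bounds come from a
second-order error estimate for the convex hull of a sampled menu. We give
applications to communication complexity and to smooth distributions.
\end{abstract}

{\small\textbf{Keywords:} menu size, revenue maximization, mechanism design,
convex hull}

\section{Introduction}
Let a seller offer $n$ goods to one buyer, whose values $v\in[0,\infty)^n$ are
drawn from a distribution $F$. The seller posts a menu of entries $(q,t)$, where
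$q\in[0,1]^n$ lists the probabilities of receiving the goods and $t$ is a price.
The buyer picks an entry that maximizes $q^\top v-t$, or leaves. Let $\Rev(F)$ be
the supremum of the expected payment over all menus, and $\Rev_M(F)$ the supremum
over menus with at most $M$ entries. We are interested in the worst-case size of
$\Rev(F)-\Rev_M(F)$.

For one good, a single entry is optimal \cite{Mye81}. For two goods, the optimum
may need infinitely many entries, even if the values are independent and
identically distributed (iid) \cite{DDT17}. This leads to a question of Hart and
Nisan \cite{HN19}: How many entries are needed to lose at most $\varepsilon$ in
revenue?

\textbf{Applications}. Menu size is a standard measure of the complexity of a
selling mechanism. Its logarithm is the number of bits needed to run the mechanism
\cite{BGN22}, and small menus are used to learn mechanisms from samples
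\cite{DHN14}.

\textbf{Related work}. For values in $[0,1]^2$, Hart and Nisan \cite{HN19} showed
by rounding that $O(\varepsilon^{-4})$ entries suffice for an additive loss of
$\varepsilon$. For fixed $n$, this method gives $O(\varepsilon^{-2n})$, see also
\cite{DHN14}. For unbounded correlated values, no menu size guarantees a positive
fraction of the revenue \cite{HN19}. For unbounded independent values, Babaioff,
Gonczarowski and Nisan \cite{BGN22} showed that $(\log n/\varepsilon)^{O(n)}$
entries give a $(1-\varepsilon)$-fraction. Gonczarowski \cite{Gon18} proved that
$\Omega(\varepsilon^{-1/4})$ entries can be necessary for two iid goods. He also
lowered the upper bound for two goods to $O(\varepsilon^{-2})$ under the hazard
condition of McAfee and McMillan \cite{MM88}. The correct exponent was left open,
and we know of no later improvement of these bounds. Second-order approximation
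has been used in other pricing models, such as the FedEx problem \cite{SSW18} and
screening with quadratic costs \cite{BYZ21}.

Our starting point is the work of Lew, Bonalli, Janson and Pavone \cite{LBJP23} on
convex hull estimation. They show that the images of a $\delta$-cover of a smooth
boundary under a submersion recover the convex hull of the image with error
$O(\delta^2)$, where a Lipschitz argument gives $O(\delta)$. Their idea is to cover
the inputs and to measure the error against supporting hyperplanes. There the
first-order term vanishes, even if the image is not smooth. The buyer's utility is
the support function of the convex hull of the menu, and rounding is the analog of
the Lipschitz argument. This suggests that the known exponent is twice too large.

\textbf{Contributions}. We confirm this and prove a matching lower bound.

\begin{theorem}[Revenue lost with $M$ entries]\label{thm:main}
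Let $n\geq2$. There are $c_n,C_n>0$ such that the following hold for every integer
$M\geq1$.
\begin{enumerate}
\item[(i)] Every distribution $F$ on $[0,1]^n$ satisfies
$\Rev(F)-\Rev_M(F)\leq4n\,M^{-1/n}$.
\item[(ii)] Every product distribution $F$ on $[0,\infty)^n$ with $\Rev(F)<\infty$
satisfies
\[\Rev(F)-\Rev_M(F)\leq C_nM^{-1/n}\,\Rev(F).\]
\item[(iii)] There is a finitely supported distribution $G$ on $[\frac12,1]$ such
that $F=G^n$ satisfies
\[\Rev(F)-\Rev_M(F)\geq c_nM^{-1/n}.\]
\end{enumerate}
\end{theorem}

\textbf{Consequences of Theorem \ref{thm:main}}.
\begin{enumerate}
\item \textit{Menu size}: Since $\Rev(F)\leq n$ in (iii), the worst-case menu size
is $\Theta(\varepsilon^{-n})$ in the additive problem of \cite{HN19,Gon18} and in
the multiplicative problem of \cite{BGN22}. For two goods, it is
$\Theta(\varepsilon^{-2})$.
\item \textit{Communication} (Section \ref{sec:comm}): The worst-case number of
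bits is $n\log_2(1/\varepsilon)+O(1)$.
\item \textit{Smooth distributions} (Section \ref{sec:smooth}): The method gives
the faster rate $M^{-2/n}$ for $C^1$ densities, and $M^{-2/(n-1)}$ under the
hazard condition.
\end{enumerate}

\textbf{Sketch of proof}. The argument has three parts.
\begin{enumerate}
\item We use the sum of a type and its allocation as the input. A $\delta$-cover
of these inputs has $O(\delta^{-n})$ points and preserves the utility up to
$O(\delta^2)$ (Lemma \ref{lem:second}). A discount of order $\delta$ then preserves
the revenue up to $O(\delta)$.
\item For the lower bound, we put a Pareto-like law on a slightly irregular grid
with about $N$ values per good. An exact revenue identity rewards the buyer's
utility and penalizes kinks of the utility that fall between grid points (Lemma
\ref{lem:identity}). A menu with $O(N^n)$ entries earns the reward at almost no
penalty (Lemma \ref{lem:large}).
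\item If a menu has far fewer than $N^n$ entries, its utility is, on average,
locally almost affine in some direction. Straight lines cannot follow the layers
of the grid, so such a menu cannot earn the reward (Lemma \ref{lem:small}).
\end{enumerate}

\textbf{Outline}. \textbf{Section \ref{sec:background}} fixes the model.
\textbf{Section \ref{sec:upper}} proves the upper bounds, and \textbf{Section
\ref{sec:lower}} the lower bound. \textbf{Section \ref{sec:applications}} contains
the applications, and \textbf{Section \ref{sec:conclusion}} lists remaining
questions. Two geometric lemmas are proved in the appendix.

\section{Notations and background}\label{sec:background}
\textbf{Notations}. We write $\|\cdot\|$ for the Euclidean norm, $e_1,\dots,e_n$
for the standard basis, $\one=\sum_ie_i$, and $r_+=\max(r,0)$. The letter $C$
denotes positive constants that depend only on $n$ and may change from line to
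line. Constants $C_P$ may also depend on a parameter $P$ introduced in Section
\ref{sec:lower}.

\textbf{Menus}. An \textit{entry} is a pair $(q,t)\in[0,1]^n\times[0,\infty)$,
which we identify with the affine function $\ell(v)=q^\top v-t$. The \textit{null
entry} is $(0,0)$. The \textit{utility} of a non-empty compact set $\K$ of entries
is $u_\K=\max_{\ell\in\K}\ell$. It is convex on $\R^n$, and non-decreasing and
$1$-Lipschitz in each coordinate. An entry is \textit{active} at $v$ if it attains
the maximum at $v$.

\begin{definition}[Mechanism]
A \textit{mechanism} is a Borel map from types $v\in[0,\infty)^n$ to entries
$(q(v),t(v))$ such that
\[u(v):=q(v)^\top v-t(v)\geq\max\big(0,\,q(v')^\top v-t(v')\big)
\quad\text{for all }v,v'.\]
Its \textit{menu} is its range together with the null entry, its \textit{size} is
the number of non-null entries, and its \textit{revenue} is $\E[t(v)]$.
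\end{definition}

A finite set of entries that contains the null entry defines a mechanism once we
choose an active entry for each type. Excluding negative prices is the usual
normalization \cite{HN19}.

The next lemma is the standard discounting argument, see \cite{BBHM08,HN19}.

\begin{lemma}[Discounting]\label{lem:discount}
Let $\varepsilon\in(0,1)$, $\xi\geq0$, and $\tilde v=v/(1-\varepsilon)$. Let
$\ell,\ell'$ be entries with prices $t,t'$. If $\ell'(v)\leq\ell(v)$ and
$\ell'(\tilde v)\geq\ell(\tilde v)-\xi$, then
$t'\geq t-(1-\varepsilon)\xi/\varepsilon$.
\end{lemma}
\begin{proof}
We have $\ell(v)=(1-\varepsilon)\ell(\tilde v)-\varepsilon t$, and likewise for
$\ell'$. Thus, $0\geq\ell'(v)-\ell(v)\geq-(1-\varepsilon)\xi-\varepsilon(t'-t)$.
\end{proof}

Note that $q^\top v-(1-\varepsilon)t=(1-\varepsilon)\ell(\tilde v)$. Thus, if all
prices are multiplied by $1-\varepsilon$, type $v$ ranks the entries as $\tilde v$
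did before. We also use the following consequence of the results of \cite{HN17}.

\begin{theorem}[\cite{HN17}]\label{thm:hn}
If $v_1,\dots,v_n\geq0$ are independent with joint law $F$, then
$\Rev(F)\leq C\sum_i\sup_{x\geq0}x\,\Prob(v_i\geq x)$.
\end{theorem}

\section{Upper bounds}\label{sec:upper}
\subsection{Second-order error bound for the utility}
The theorem of \cite{LBJP23} does not apply to the map from types to entries,
which may be discontinuous. Its argument does carry over if the input is the sum
of the type and the allocation. This is Minty's parametrization \cite{Min62}. The
resulting bound is a form, adapted to boxes, of the polytope approximation of
Dudley \cite{Dud74} and of Bronshtein and Ivanov \cite{BI75}.

\begin{lemma}[Sampling a menu]\label{lem:second}
Let $\K$ be a non-empty compact set of entries,
$\mathcal V=\prod_i[a_i,a_i+V_i]$ with $V_i\geq0$, and $m_1,\dots,m_n\geq1$ be
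integers. There is a set $\cS\subseteq\K$ of at most $\prod_im_i$ entries such
that
\[0\leq u_\K-u_\cS\leq\sum_i\frac{V_i}{m_i^2}\quad\text{on }\mathcal V.\]
\end{lemma}
\begin{proof}
For each $y\in[0,1]^n$, let $v=(a_i+V_iy_i)_i$, choose an entry $\ell=(q,t)$ that
is active at $v$, and let $z=y+q\in[0,2]^n$. Partition $[0,2]^n$ into $\prod_im_i$
boxes with sides $2/m_i$. For each box that contains some $z$, put the entry of
one such $y$ in $\cS$.

Fix $y$, and let $y',v',\ell',q',z'$ be the selected data in the same box. Since
$\ell'$ is active at $v'$, we have $(\ell-\ell')(v')\leq0$. Thus,
\[(\ell-\ell')(v)\leq(q-q')^\top(v-v')=\sum_iV_i(q_i-q_i')(y_i-y_i')
\leq\sum_iV_i\frac{(z_i-z_i')^2}{4}\leq\sum_i\frac{V_i}{m_i^2}.\qedhere\]
\end{proof}

\subsection{Bounded values (proof of Theorem \ref{thm:main}(i))}
\begin{proof}
Let $m=\lfloor M^{1/n}\rfloor\geq M^{1/n}/2$. It suffices to lose at most $2n/m$.
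Payments are at most $n$, so we may assume that $m\geq2$. Let $\varepsilon=1/m$.

Fix a mechanism, and let $\K$ be the closure of the set of entries chosen on
$[0,1]^n$, together with the null entry. Apply Lemma \ref{lem:second} on
$[0,1/(1-\varepsilon)]^n$ with all $m_i=m$, and add the null entry to $\cS$. The
error is at most $\xi=n\varepsilon^2/(1-\varepsilon)$. Let $v\in[0,1]^n$. By Lemma
\ref{lem:discount}, every entry of $\cS$ that is active at $\tilde v$ has price at
least $t(v)-n\varepsilon$. After we multiply the prices by $1-\varepsilon$, type
$v$ pays at least $(1-\varepsilon)(t(v)-n\varepsilon)\geq t(v)-2n\varepsilon$.
\end{proof}

\subsection{Independent values (proof of Theorem \ref{thm:main}(ii))}
As in \cite{BGN22}, we treat expensive entries separately, using that two values
are rarely large together. We sample the cheap entries with Lemma
\ref{lem:second} on dyadic boxes.

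\begin{proof}
We may assume that $\Rev(F)>0$ and rescale so that $\Rev(F)=1$. Fix a mechanism
and $\varepsilon\in(0,\frac12]$. It suffices to find a mechanism of size at most
$C\varepsilon^{-n}$ with revenue at least $\E[t(v)]-C\varepsilon$. Let
$\tilde v=v/(1-\varepsilon)$ and $T=\varepsilon^{-3}$. Selling only good $i$ shows
that $\Prob(v_i\geq x)\leq1/x$, so $\Prob(\tilde v_i\geq x)\leq2/x$.

Let $\K$ be the set of entries of price at most $T$ in the closed convex hull of
the menu. At every $v$, some active entry of $\K$ has price $\min(t(v),T)$. This
is clear if $t(v)\leq T$, in which case $u_\K(v)=u(v)$. Otherwise, move any active
entry of $\K$ towards $(q(v),t(v))$ until its price is $T$. This does not decrease
its value at $v$.

\textit{Step 1: Sample the cheap entries.} Consider the boxes $\prod_i[0,V_i]$
where each $V_i$ is a power of two in $[1,2\varepsilon^{-4}]$. There are at most
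$C\log^n(1/\varepsilon)$ of them. Let $\Pi=\prod_iV_i$ and
$\xi_V=\varepsilon^2\Pi^{3/4}$. Apply Lemma \ref{lem:second} to $\K$ on each box
with $m_i=\lceil\sqrt{V_i/\xi_V}\,\rceil$, so the error is at most $n\xi_V$.
Expanding the product gives
\[\prod_im_i\leq\prod_i\big(1+\varepsilon^{-1}V_i^{1/2}\Pi^{-3/8}\big)
\leq1+\varepsilon^{-1}\sum_iV_i^{1/8}+C\varepsilon^{-n}\Pi^{-1/4}
\leq C\varepsilon^{-3/2}+C\varepsilon^{-n}\Pi^{-1/4}.\]
Let $\cS$ consist of all these samples and the null entry. Since
$\sum_V\Pi^{-1/4}\leq C$ and $n\geq2$, we have $|\cS|\leq C\varepsilon^{-n}$.

Let $t_0\leq T$ be the price of the entry that $\tilde v$ chooses in $\cS$. By
independence, the smallest box containing $\tilde v$ has sides $V$ with
probability at most $4^n/\Pi$. In that case,
$t_0\geq\min(t(v),T)-n\xi_V/\varepsilon$ by Lemma \ref{lem:discount}. The
probability that no box contains $\tilde v$ is at most $2n\varepsilon^4$. Thus,
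\begin{equation}\label{eq:cheap}
\E[t_0]\geq\E[\min(t(v),T)]-C\varepsilon.
\end{equation}

\textit{Step 2: Bound the payments above $T$ on an axis.} Define
\[t_i(x)=t(xe_i),\qquad\psi_i(x)=x-u_\K(xe_i)-T,\qquad
Q_i=\sup_{x\geq0}\psi_i(x)_+\,\Prob(\tilde v_i\geq x)\leq2.\]
We claim that $\E[(t_i(\tilde v_i)-T)_+]\leq Q_i$. By Lemma \ref{lem:discount}
with $\xi=0$, $t_i$ is non-decreasing. We may assume that
$x_0=\inf\{x:t_i(x)>T\}$ is finite. Note that $x_0\geq T$. Let
$\bar q=\max\{q_i:(q,T)\in\K\}$. By the remark before Step 1 and by continuity,
$u_\K(xe_i)$ equals $u(xe_i)$ for $x\leq x_0$, and $\bar qx-T$ for $x\geq x_0$.

Thus, $h(x)=u(xe_i)-u_\K(xe_i)\geq0$ vanishes on $[0,x_0]$ and is convex with
slopes at most $1-\bar q$. Hence $h(x)=\int(x-y)_+\,\nu(\dd y)$ for a measure
$\nu$ on $[x_0,\infty)$ of mass at most $1-\bar q$. If $t_i(x)>T$, then
$q_i(xe_i)-\bar q$ is at most the right derivative of $h$ at $x$, so
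\[t_i(x)-T=(q_i(xe_i)-\bar q)x-h(x)\leq\int_{y\leq x}y\,\nu(\dd y).\]
Taking expectations proves the claim, since $\psi_i(y)=(1-\bar q)y$ for
$y\geq x_0$.

\textit{Step 3: Bound all payments above $T$.} Let $\mathcal E_i$ be the event
$\sum_{j\neq i}\tilde v_j\leq1/\varepsilon$. It is independent of $\tilde v_i$,
and $\Prob(\mathcal E_i)\geq1-C\varepsilon$. On $\mathcal E_i$, apply Lemma
\ref{lem:discount} with $\xi=1/\varepsilon$ to the entries chosen by $v$ and by
$\tilde v_ie_i$. This gives $t(v)\leq t_i(\tilde v_i)+\varepsilon^{-2}$.

If no $\mathcal E_i$ occurs, two coordinates of $v$ exceed
$\lambda=1/(2n\varepsilon)$. Let $\pi_i=\Prob(v_i>\lambda)\leq2n\varepsilon$. For
$i\neq j$ with $\pi_i\pi_j>0$, Theorem \ref{thm:hn} applied to the conditional law
gives
\[\E\big[t(v)\,;\,v_i,v_j>\lambda\big]
\leq C\pi_i\pi_j\big(\pi_i^{-1}+\pi_j^{-1}+n\big)\leq C\varepsilon.\]
Finally, $\Prob(t(v)>T)\leq\varepsilon^3$ by Markov's inequality. With Step 2, we
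obtain
\begin{equation}\label{eq:tail}
\E[(t(v)-T)_+]\leq\sum_iQ_i+C\varepsilon.
\end{equation}

\textit{Step 4: Add one expensive entry per good.} For each $i$ with
$Q_i>\varepsilon$, choose $r_i$ with
$\psi_i(r_i)\Prob(\tilde v_i\geq r_i)\geq Q_i-\varepsilon$, and add the entry
$(e_i,T+\psi_i(r_i)-1/\varepsilon)$. Its price exceeds $T/2>1/\varepsilon$. Let
$\tilde v$ switch to a best new entry whenever that entry is at least as good as
its choice in $\cS$, and let $\hat t$ be the price paid.

A switch to the $i$-th new entry gives
$\hat t\geq t_0+\psi_i(r_i)-1/\varepsilon$. It requires $\tilde v_i\geq T/2$, so
switches have probability at most $C\varepsilon^3$. On
$\mathcal E_i\cap\{\tilde v_i\geq r_i\}$, the $i$-th new entry is worth
\[u_\K(r_ie_i)+(\tilde v_i-r_i)+1/\varepsilon\geq u_\K(\tilde v)\]
and the other new entries have negative value, so this switch occurs. Thus,
\[\E[\hat t\,]\geq\E[t_0]+\sum_iQ_i-C\varepsilon\geq\E[t(v)]-C\varepsilon\]
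by \eqref{eq:cheap} and \eqref{eq:tail}. Multiplying all prices by $1-\varepsilon$
gives a mechanism with revenue $(1-\varepsilon)\E[\hat t\,]$.
\end{proof}

\section{Lower bound}\label{sec:lower}
We work with values in $[N,2N]$ and show that menus with far fewer than $N^n$
entries lose a constant amount of revenue. Dividing values and prices by $2N$ will
give Theorem \ref{thm:main}(iii).

\subsection{The distribution and its revenue identity}
Let $\kappa\in(0,1]$, let $P$ be a multiple of $2n$ such that
$\eta:=4n/P\leq1/10$, and let $N$ be a multiple of $P$. Let $\Lambda$ be the
$1$-periodic function with $\Lambda(r)=(1-|2nr-1|)_+$ on $[0,1]$. It is
$2n$-Lipschitz, with maximum $1$ and mean $1/(2n)$. Define
\[\theta(r)=r+\Lambda(r/P),\qquad x_l=\theta^{-1}(l),\qquad g_l=x_{l+1}-x_l
\qquad(l\in\Z).\]
The slopes of $\theta$ are $1$ and $1\pm\eta/2$, and its values at its breakpoints
are integers. Thus, $\theta$ is affine on each $[x_l,x_{l+1}]$, and
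\[|g_l-1|\leq\eta,\qquad|x_l-l|\leq1,\qquad x_l=l\ \text{ if $P$ divides $l$}.\]
For $k\in\Z^n$, we write $x_k=(x_{k_1},\dots,x_{k_n})$.

Let $\alpha=(1+\kappa/N)/n\in[1/n,1]$. Define tail probabilities by $S_N=1$,
\[S_{l+1}=\frac{S_l}{1+\alpha g_l/x_l}\quad(N\leq l<2N),\]
and $S_{2N+1}=0$. The values are iid, and each equals $x_l$ with probability
$p_l=S_l-S_{l+1}$ for $N\leq l\leq2N$. Since $1+\alpha g_l/x_l\leq x_{l+1}/x_l$,
\begin{equation}\label{eq:weights}
p_lx_l=\alpha S_{l+1}g_l\ \ (l<2N),\qquad S_l\geq p_{2N}\geq\frac12,\qquad
p_l\geq\frac1{8nN}\qquad(N\leq l\leq2N).
\end{equation}

Consider a mechanism of finite size, and let $u:\R^n\to\R$ be the utility of its
menu. For $k\in\{N,\dots,2N\}^n$, let $\ell_k$ be the entry chosen by $x_k$ and
$q(k)$ be its allocation. If $k_i<2N$, define the \textit{slack}
\[\sigma_i(k)=(u-\ell_k)(x_{k+e_i})=u(x_{k+e_i})-u(x_k)-g_{k_i}q_i(k)\geq0.\]
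Let $k^{i,l}$ denote $k$ with its $i$-th coordinate replaced by $l$. The next
identity is a Lagrangian of the kind used in \cite{DDT17,CDW16}. Expectations are
over the random type $x_k$.

\begin{lemma}[Revenue identity]\label{lem:identity}
The revenue equals $R_0+\frac\kappa N\E[u]-D$, where $R_0=2nNp_{2N}$ and
\[D=\sum_i\E\bigg[\alpha u(x_{k^{i,N}})
+\alpha\sum_{l=N}^{2N-1}S_{l+1}\sigma_i(k^{i,l})
+2Np_{2N}\big(1-q_i(k^{i,2N})\big)\bigg]\geq0.\]
\end{lemma}
\begin{proof}
Fix $i$ and the other coordinates of $k$, and let $u_l=u(x_{k^{i,l}})$. By
\eqref{eq:weights},
\[\sum_{l=N}^{2N-1}p_lx_lq_i(k^{i,l})
=\alpha\sum_{l=N}^{2N-1}S_{l+1}\big(u_{l+1}-u_l-\sigma_i(k^{i,l})\big).\]
Summation by parts gives $\sum_lS_{l+1}(u_{l+1}-u_l)=\sum_{l=N}^{2N}p_lu_l-u_N$.
We add the term $l=2N$, average over the other coordinates, and sum over $i$. This
gives $\E[q^\top v]=R_0+n\alpha\E[u]-D$. The revenue is $\E[q^\top v]-\E[u]$.
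\end{proof}

\subsection{A large menu earns the reward}
\begin{lemma}[Large menus]\label{lem:large}
If $P$ is large enough in terms of $n$, there is a mechanism of finite size with
$u(2N\one)=N/4$ and $D\leq C\sqrt\eta$.
\end{lemma}
\begin{proof}
Let $\Phi(r)=\frac14(r-(2n-1)N)_+^2$. For $\beta>0$ chosen below, define
\[U(v)=\frac1N\Big(\Phi(\one^\top v)+\beta\|v-N\one\|^2\Big).\]
Let $\lambda_k$ be the affine function that agrees with $U$ at
$x_k,x_{k+e_1},\dots,x_{k+e_n}$.

\textit{Step 1: Show that $\lambda_k\leq U$ at all grid points.} Let $a\in\Z^n$,
$y=x_{k+a}-x_k$, and $r_0=\one^\top x_k$. The function
$\phi(r)=\Phi(r_0+r)-\Phi(r_0)-\Phi'(r_0)r$ is convex, with $\phi(0)=0$ and
$|\phi'(r)|\leq|r|/2$. We have
\[N(U-\lambda_k)(x_{k+a})
=\bigg[\phi(\one^\top y)-\sum_i\frac{\phi(g_{k_i})}{g_{k_i}}y_i\bigg]
+\beta\sum_iy_i(y_i-g_{k_i}).\]
Each term of the last sum is at least $(1-\eta)^2a_i(a_i-1)\geq0$. If
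$a\in\{0,1\}^n$, the bracket is non-negative, since $\phi$ is superadditive on
$[0,\infty)$. Otherwise, some $a_i\notin\{0,1\}$ has $|a_i|=\|a\|_\infty$, so the
last sum is at least $\|a\|_\infty^2/3$. Since $|y_i-a_i|\leq\eta|a_i|$, the
bracket is at least
\[\phi(\one^\top a)-(\one^\top a)\phi(1)-C_1\eta\|a\|_\infty^2
\geq-C_1\eta\|a\|_\infty^2,\]
where $C_1$ depends only on $n$. The last inequality holds because $\phi$ is
convex and the integer $\one^\top a$ is not in $(0,1)$. We take $\beta=3C_1\eta$,
with $P$ so large that $\beta\leq1/10$.

\textit{Step 2: Define the menu.} Let $\tau=n\beta N$ and
$k\in\{N,\dots,2N\}^n$. The slopes of $\lambda_k$ lie in $[0,1]$, because
$0\leq\partial_iU\leq(\frac12+2\beta)(N+2)/N\leq1$ on $[x_k,x_{k+e_i}]$. Start
from $\lambda_k-\tau$ if $U(x_k)>\tau$, and from $0$ otherwise. For each $i$ with
$k_i=2N$, raise the $i$-th slope to $1$ by adding a non-negative multiple of
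$v_i-2N$. Call the result $\ell_k$.

By Step 1, $\ell_k\leq(U-\tau)_+$ at all grid points of $[N,2N]^n$, with equality
at $x_k$. In particular, $\ell_k(0)\leq\ell_k(N\one)\leq0$, so $\ell_k$ is an
entry. Thus, these entries and the null entry define a mechanism in which $x_k$
chooses $\ell_k$, and $u=(U-\tau)_+$ at these grid points. In particular,
$u(2N\one)=N/4$.

\textit{Step 3: Bound $D$.} The first term of $D$ vanishes since $U(x_k)\leq\tau$
if some $k_i=N$. The third vanishes by construction. The function $U$ is
non-decreasing on $[N,2N]^n$, so $\sigma_i(k)=0$ unless
$U(x_k)\leq\tau<U(x_{k+e_i})$. This happens at most once on each grid line. In
that case, $\Phi(\one^\top x_k)\leq n\beta N^2$, so
\[\sigma_i(k)\leq U(x_{k+e_i})-U(x_k)\leq2\big(\sqrt{n\beta}+1/N+2\beta\big)
\leq C\sqrt\eta,\]
where we used $1/N\leq\eta$. Thus, $D\leq C\sqrt\eta$.
\end{proof}

\subsection{Small menus do not earn the reward}
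\begin{lemma}[Small menus]\label{lem:small}
Let $J\geq4$ be an integer and $\gamma\in(0,1)$. Let $N\geq\gamma^{-6}$ be a
multiple of $JP$ that is large enough in terms of $n,J,P$. Every mechanism of size
at most $(\gamma^6N)^n$ satisfies
\[\frac{u(2N\one)}{N}\leq\frac{3n}{J}+CJ^n(D+\eta)+C_PJ^n\gamma.\]
\end{lemma}

It is essential that the constant in front of $D+\eta$ does not depend on $P$. We
prove the lemma after four intermediate results.

Let $\I=\{N+1,\dots,2N-1\}^n$. For $k\in\I$, define
\[H_{ij}(k)=q_j(k)-q_j(k-e_i),\quad s(k)=\sum_{i,j}\sigma_j(k-e_i),\quad
E(k)=s(k)+\sum_{i,j}|H_{ii}(k)-H_{ij}(k)|.\]
The matrix $H$ is a discrete Hessian of $u$. Let $b$ be the maximum of $u$ on the
faces $\{v_i=N\}$ of $[N,2N]^n$. By monotonicity, it is attained at one of the
corners $2N\one-Ne_i$. By \eqref{eq:weights} and the definition of $D$,
\begin{equation}\label{eq:deficit}
b\leq CD,\qquad\sum_{k\in\I}s(k)\leq CDN^{n-1}.
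\end{equation}

For $k\in\I$ and $i\neq j$, we have
\begin{equation}\label{eq:hessian}
H_{ii}\geq0,\qquad H_{ij}\leq(1+3\eta)H_{ii}+2s,\qquad H_{ij}\leq H_{jj}+2s.
\end{equation}
Indeed, $\ell_k-\ell_{k-e_i}$ has gradient $(H_{i1},\dots,H_{in})$. It is
non-negative at $x_k$, non-positive at $x_{k-e_i}$, and at most $s$ at
$x_{k-e_i+e_j}$. Thus, $H_{ii}\geq0$ and $g_{k_j}H_{ij}-g_{k_i-1}H_{ii}\leq s$,
which gives the first two inequalities. For the third,
$\ell_{k-e_i}-\ell_{k-e_j}$ has $j$-th slope $H_{jj}-H_{ij}$, is non-positive at
$x_{k-e_j}$, and is at least $-s$ at $x_k$.

\begin{lemma}[The Hessian has almost equal entries]\label{lem:transversal}
Let $J$ divide $N$, and $\I_J=\{N+1,\dots,2N-N/J\}^n$. Then,
$\sum_{k\in\I_J}E(k)\leq CJ(D+\eta)N^{n-1}$.
\end{lemma}
\begin{proof}
Fix $i\neq j$. Let $d_i=(2N-k_i)/N$, $X_{ij}=H_{ii}-H_{ij}$, and $\chi=q_i-q_j$.
Then, $X_{ij}(k)=\chi(k)-\chi(k-e_i)$ and $X_{ji}(k)=\chi(k-e_j)-\chi(k)$. With
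$\mathcal F_i=\{k^{i,N}:k\in\I\}$, summation by parts gives
\[\sum_\I d_iX_{ij}=\frac1N\sum_\I\chi-\frac{N-1}N\sum_{\mathcal F_i}\chi,\qquad
\sum_\I d_jX_{ji}=-\frac1N\sum_\I\chi+\frac{N-1}N\sum_{\mathcal F_j}\chi.\]
Since $g_{k_j}q_j(k)\leq u(x_{k+e_j})-u(x_k)$, the sum of $q_j$ over a line of
$\mathcal F_i$ in direction $e_j$ is at most $2b$. Thus,
\[\sum_\I(d_iX_{ij}+d_jX_{ji})\leq\sum_{\mathcal F_i}q_j+\sum_{\mathcal F_j}q_i
\leq4bN^{n-2}.\]
By \eqref{eq:hessian}, the negative part of $X_{ij}$ is at most
$3\eta H_{ii}+2s$, and $\sum_\I H_{ii}\leq N^{n-1}$ by telescoping. The same holds
with $i$ and $j$ exchanged. With \eqref{eq:deficit}, we obtain
$\sum_\I d_i|X_{ij}|\leq C(D+\eta)N^{n-1}$. Finally, $d_i\geq1/J$ on $\I_J$.
\end{proof}

Let $\Theta(v)=\sum_i\theta(v_i)$. The grid points lie on the \textit{layers}
$\{\Theta=\lambda\}$, $\lambda\in\Z$. The next result is the reason for using an
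irregular grid. It is proved in Appendix \ref{app:lines}.

\begin{lemma}[Lines leave the layers]\label{lem:lines}
There are $c_0\in(0,\frac14]$ and $T_0\geq1$, depending only on $n$, such that for
every $k\in\Z^n$ and every unit vector $\omega$, the set of $r\in[0,T_0P]$ with
$\mathrm{dist}(\Theta(x_k+r\omega),\Z)\geq c_0$ has measure at least $c_0P$.
\end{lemma}

For $v\in\R^n$, let $v^\pm=v\pm\frac{c_0}2e_1$, and define
\[\Delta(v)=u(v^+)+u(v^-)-2u(v),\qquad\cN(v)=\{k\in\Z^n:\|k-v\|_\infty\leq4\}.\]

\begin{lemma}[The utility is almost affine between layers]\label{lem:slab}
If $\cN(v)\subseteq\I$ and $\mathrm{dist}(\Theta(v),\Z)\geq c_0$, then
$\Delta(v)\leq C\sum_{k\in\cN(v)}E(k)$.
\end{lemma}
\begin{proof}
Let $\bar E=\sum_{\cN(v)}E$ and $\lambda=\lfloor\Theta(v)\rfloor$. Since $\theta$
is $2$-Lipschitz, $\Theta(v^\pm)\in[\lambda,\lambda+1]$. On each box of the grid,
$\Theta$ is affine, is an integer at the vertices, and changes by one along each
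edge. Thus, each of $v^\pm$ is a convex combination of vertices $x_k$ of its box
with $\one^\top k\in\{\lambda,\lambda+1\}$. For these vertices, $k$ and $k-e_1$
are in $\cN(v)$.

Let $k\in\cN(v)$. By \eqref{eq:hessian}, $H_{ii}\leq H_{ij}+E\leq H_{jj}+3E$, so
any two entries of $H(k)$ differ by at most $5E(k)$. Thus, the slopes of
$\ell_{k-e_i}-\ell_{k-e_j}$ are at most $5E(k)$ in absolute value, and so is its
value at $x_k$. Any two indices of $\cN(v)$ with sum $\lambda$ are joined by at
most $C$ steps of the form $k-e_i\to k-e_j$ with $k\in\cN(v)$: at each step, move
two coordinates towards the target. Thus, their entries differ by at most
$C\bar E$ at all grid points indexed by $\cN(v)$.

Let $\ell$ be one of these entries. At a vertex with $\one^\top k=\lambda$, we
have $u=\ell_k$. At a vertex with $\one^\top k=\lambda+1$, we have
$u\leq\ell_{k-e_1}+s(k)$. Thus, $u-\ell\leq C\bar E$ at these vertices, and at
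$v^\pm$ by convexity. Since $(u-\ell)(v)\geq0$, the result follows.
\end{proof}

The size of the menu enters only through the next lemma. Let
$L=\lceil T_0P\rceil+5$, and tile $\R^n$ by the cubes $La+[0,L)^n$, $a\in\Z^n$,
which we call \textit{blocks}. For a block $B$, let $B^*$ be the concentric closed
cube of side $3L$. Let $\Q_B$ be the set of allocations of the entries that are
active somewhere on $B^*$. Define its \textit{width}
\[w_B=\min_{\|\omega\|=1}\ \max_{q,q'\in\Q_B}(q-q')^\top\omega.\]

\begin{lemma}[Small menus are locally thin]\label{lem:width}
Let $\gamma\in(0,1)$ and $N\geq\max(L,\gamma^{-6})$. If the mechanism has size at
most $(\gamma^6N)^n$, then $\sum_Bw_B\leq C_P\gamma N^{n-1}$, where the sum is
over the blocks that meet $[N,2N]^n$.
\end{lemma}

The proof is a volume argument, given in Appendix \ref{app:width}.

\begin{proof}[Proof of Lemma \ref{lem:small}]
Let $A=N/J$, which is a multiple of $P$, and assume that $A>2L$.

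\textit{Step 1: Bound the curvature in one block.} Let $B$ be a block that meets
$[N+A,2N-2A]^n$, so $B^*\cap\Z^n\subseteq\I_J$. Let $\omega$ attain the minimum
that defines $w_B$, and let $x_k\in B$. Using $u\geq\ell_k$ at $x_k^+$ and
$u\geq\ell_{k-e_1}$ at $x_k^-$ gives
\[\Delta(x_k)\geq\tfrac{c_0}2H_{11}(k)-s(k).\]
On $B^*$, the slopes of $u$ in direction $\omega$ lie in an interval of length
$w_B$. Thus,
\[\Delta(x_k)\leq\Delta(x_k+r\omega)+2rw_B\qquad(0\leq r\leq T_0P).\]
We average over the values of $r$ given by Lemma \ref{lem:lines} and apply Lemma
\ref{lem:slab}:
\[H_{11}(k)\leq Cs(k)+\frac CP\int_0^{T_0P}\sum_{k'\in\cN(x_k+r\omega)}E(k')\,\dd r
+C_Pw_B.\]
All the indices $k$ and $k'$ lie in $B^*$. The vector $\omega$ is the same for the
whole block, so for fixed $r$, each $k'$ occurs for at most $11^n$ indices $k$.
Summing over $k$ gives
\[\sum_{k:\,x_k\in B}H_{11}(k)\leq C\sum_{k'\in B^*\cap\Z^n}E(k')+C_Pw_B.\]

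\textit{Step 2: Sum over the blocks.} Each point lies in at most $4^n$ of the
cubes $B^*$. By Lemmas \ref{lem:transversal} and \ref{lem:width},
\[\sum_{k\in\{N+A,\dots,2N-2A\}^n}H_{11}(k)\leq\zeta N^{n-1},\qquad
\zeta:=CJ(D+\eta)+C_P\gamma.\]

\textit{Step 3: Integrate along one line.} There are at least $A^{n-1}$ indices
$k'\in\{2N-3A,\dots,2N-2A\}^{n-1}$. Since $H_{11}\geq0$, one of them satisfies
\[q_1(2N-2A,k')-q_1(N+A,k')\leq J^{n-1}\zeta.\]
The point $(N+2A,x_{k'})$ is coordinatewise at most $(N+2A,2N-2A,2N,\dots,2N)$,
which lies on the segment between $2N\one-Ne_1$ and $2N\one-Ne_2$. Thus,
$u(N+2A,x_{k'})\leq b$. Since $u\geq0$, this gives $q_1(N+A,k')\leq b/A$. By the
Lipschitz bound and convexity,
\[u(2N\one)\leq3nA+u(2N-2A,x_{k'})\leq3nA+u(N,x_{k'})+Nq_1(2N-2A,k').\]
Thus, $u(2N\one)\leq3nA+(1+J)b+NJ^{n-1}\zeta$. We divide by $N$ and use
\eqref{eq:deficit}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(iii)}
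\begin{proof}
Let $\rho=2^{-n-4}$. With the constants of Lemma \ref{lem:small}, we choose in
this order:
\begin{itemize}
\item $J\geq4$ such that $3n/J\leq\rho/4$;
\item $\kappa\in(0,1]$ such that $2nCJ^n\kappa\leq\rho/4$;
\item $P$ such that $CJ^n\eta\leq\rho/4$ and Lemma \ref{lem:large} gives
$D\leq\kappa\rho$;
\item $\gamma\in(0,1)$ such that $C_PJ^n\gamma\leq\rho/4$.
\end{itemize}
These choices depend only on $n$. Given $M$, let $N$ be the smallest integer
allowed in Lemma \ref{lem:small} with $(\gamma^6N)^n\geq M$. Then,
$N\leq CM^{1/n}$.

The type $2N\one$ has probability at least $2^{-n}$. By Lemmas \ref{lem:identity}
and \ref{lem:large}, some mechanism has revenue at least
$R_0+\kappa2^{-n-2}-\kappa\rho=R_0+3\kappa\rho$.

Consider a mechanism of size at most $M$ with revenue at least $R_0$. Since
$\E[u]\leq u(2N\one)\leq2nN$, Lemma \ref{lem:identity} gives $D\leq2n\kappa$. By
Lemma \ref{lem:small}, $u(2N\one)\leq\rho N$, so the revenue is at most
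$R_0+\kappa\rho$. Thus, every mechanism of size at most $M$ loses at least
$2\kappa\rho$. After dividing values and prices by $2N$, the values lie in
$[\frac12,1]$ and the loss is at least $\kappa\rho/N\geq c_nM^{-1/n}$.
\end{proof}

\subsection{Comments on Theorem \ref{thm:main}}
The menu built for (i) does not depend on $F$, and it almost preserves the payment
of every type. The distribution in (iii) depends on $M$, as the worst-case problem
allows. In contrast, the lower bound of \cite{Gon18} uses a single smooth density.
By Corollary \ref{cor:smooth} below, no fixed $C^1$ density has the worst-case
rate. The proof of (iii) uses $n\geq2$ in Lemmas \ref{lem:small} and
\ref{lem:width}, and the statement is false for $n=1$.

\section{Applications}\label{sec:applications}
\subsection{Communication complexity}\label{sec:comm}
The deterministic communication complexity of running a mechanism is the
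base-two logarithm of its number of outcomes, rounded up \cite{BGN22}. For fixed
$n$, the worst case was known to be $\Theta(\log(1/\varepsilon))$ \cite{Gon18}.
Taking logarithms in Theorem \ref{thm:main} determines it up to an additive
constant.

\begin{corollary}
Fix $n\geq2$. In the worst case, $n\log_2(1/\varepsilon)+O(1)$ bits are necessary
and sufficient for an additive loss of $\varepsilon$ with values in $[0,1]^n$. The
same holds for a relative loss of $\varepsilon$ with independent values and finite
optimal revenue.
\end{corollary}

\subsection{Smooth distributions}\label{sec:smooth}
For a smooth density, no discount is needed. Under the hazard condition of
\cite{MM88}, it is enough to sample types on the boundary, and we obtain the same
exponent as the boundary sampling of \cite{LBJP23}.

\begin{corollary}\label{cor:smooth}
Let $n\geq2$, let $F$ have a $C^1$ density $f$ on $[0,1]^n$, and let
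$\mu=(n+1)f+v^\top\nabla f$. Then, $\Rev(F)-\Rev_M(F)=O(M^{-2/n})$. If $\mu\geq0$,
then $\Rev(F)-\Rev_M(F)=O(M^{-2/(n-1)})$. The constants depend on $f$.
\end{corollary}
\begin{proof}
Every mechanism has $q=\nabla u$ almost everywhere. By the usual integration by
parts \cite{MM88,DDT17}, its revenue is
\[\int(v^\top\nabla u-u)f=\sum_i\int_{\{v_i=1\}}uf-\int u\mu.\]
Let $\K$ be as in the proof of Theorem \ref{thm:main}(i). Lemma \ref{lem:second}
gives $m^n$ entries which, with the null entry, change $u$ by at most $n/m^2$.
This proves the first bound. If $\mu\geq0$, lowering $u$ cannot decrease the term
$-\int u\mu$. Thus, it suffices to apply Lemma \ref{lem:second} on each face
$\{v_i=1\}$, with $V_i=0$, $m_i=1$, and $m_j=m$ for $j\neq i$. This uses
$nm^{n-1}$ entries and loses $O(m^{-2})$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
For every fixed number $n\geq2$ of goods, the worst-case menu size for a revenue
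loss of $\varepsilon$ is $\Theta(\varepsilon^{-n})$. The second-order accuracy of
sampled convex hulls halves the exponent given by rounding, and iid values already
rule out any further gain.

We did not optimize the constants in Theorem \ref{thm:main}. In particular, our
results do not decide the question of \cite{BGN22} on how the menu size grows with
$n$ for fixed $\varepsilon$. We also do not know the best rate for a fixed smooth
density. For two goods, the worst exponent of $1/\varepsilon$ in that problem lies
between $1/4$ \cite{Gon18} and $1$ (Corollary \ref{cor:smooth}).

\appendix
\section{Proof of Lemma \ref{lem:lines} (lines leave the layers)}\label{app:lines}
\begin{proof}
Let $a=x_k/P$ and $\lambda=P\one^\top\omega$. Then, $\Theta(x_k+rP\omega)$ differs
by the integer $\one^\top k$ from
\[\Gamma(r)=\lambda r+\sum_i\big(\Lambda(a_i+r\omega_i)-\Lambda(a_i)\big).\]
The sum is $2n^2$-Lipschitz in $r$. From now on, we treat
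$(\lambda,a,\omega)$ as free parameters, so $P$ plays no role.

\textit{Case 1: $|\lambda|\geq4n^2$.} Then, $\Gamma$ is monotone, with slopes
between $|\lambda|/2$ and $2|\lambda|$ in absolute value. On $[0,1]$, it crosses
at least $|\lambda|/4$ intervals between consecutive integers. In each one, it
spends a time at least $1/(4|\lambda|)$ at distance at least $1/4$ from $\Z$. The
total time is at least $1/16$.

\textit{Case 2: $|\lambda|\leq4n^2$.} Suppose that $\Gamma$ vanishes on
$[0,\infty)$. Then $\lambda=0$, and
$\sum_{i:\,\omega_i\neq0}\Lambda(a_i+r\omega_i)$ is constant. This is impossible,
since this sum has long-run mean at most $1/2$ and takes a value at least $1$.

The parameters $(\lambda,a\bmod\Z^n,\omega)$ range over a compact set, and
$\Gamma(r)$ depends continuously on them. Thus, there are $T_0\geq1$ and
$c\in(0,\frac14]$, depending only on $n$, such that
$\max_{[0,T_0]}|\Gamma|\geq2c$. Since $\Gamma(0)=0$ and $\Gamma$ is
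$6n^2$-Lipschitz, we have $c\leq|\Gamma|\leq2c$ on a subset of $[0,T_0]$ of
measure at least $c/(6n^2)$. On this subset, $\mathrm{dist}(\Gamma,\Z)\geq c$.

In both cases, the result holds with $c_0=c/(6n^2)$.
\end{proof}

\section{Proof of Lemma \ref{lem:width} (small menus are locally thin)}
\label{app:width}
\begin{proof}
Let $z_B$ be the center of $B$ and $\tau_B$ be the diameter of $\Q_B$. The blocks
in the sum number at most $CN^n$, and they form at most $CN^{n-1}$ rows in each
coordinate direction.

\textit{Step 1: Show that $\sum_B\tau_B\leq C_PN^{n-1}$.} Let $R=3nL$ and
\[\delta_j(z)=u(z+Re_j)+u(z-Re_j)-2u(z).\]
Let $\ell$ be active at $z_B$, with allocation $q_0$. By convexity,
$0\leq u-\ell\leq\sum_j\delta_j(z_B)$ on the convex hull of the points
$z_B\pm Re_j$. This hull contains all points within distance $1$ of $B^*$. Each
$q\in\Q_B$ is a subgradient of $u$ at a point of $B^*$, so
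$\|q-q_0\|\leq\sum_j\delta_j(z_B)$. The centers of a row in direction $e_j$ split
into $3n$ progressions of step $R$. Along each one, the sum of $\delta_j$
telescopes and is at most $R$. This proves the claim.

\textit{Step 2: Find balls with bounded overlap.} Call $B$ \textit{fat} if
$w_B>\gamma\tau_B$. By Step 1, the other blocks contribute at most
$C_P\gamma N^{n-1}$. Let $B$ be fat and $r_B=w_B/(4n)$. Every convex body in
$\R^n$ contains an ellipsoid whose dilate by $n$ about its center contains the
body \cite{Joh48}. Thus, the convex hull of $\Q_B$ contains a ball of radius
$2r_B$. Let $O_B$ be the concentric ball of radius $r_B$.

Let $p\in O_B$ and $y\in\R^n$. Some $q\in\Q_B$ satisfies
$(q-p)^\top(y-z_B)\geq r_B\|y-z_B\|$. Let $\ell$ be the corresponding entry. On
$B^*$, the function $u-\ell$ is $\tau_B$-Lipschitz and has a zero, so
$\ell(z_B)\geq u(z_B)-C_P\tau_B$. Since $u\geq\ell$,
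\[u(y)-u(z_B)-p^\top(y-z_B)\geq r_B\|y-z_B\|-C_P\tau_B.\]
Suppose that $p$ also lies in $O_{B'}$ for a fat block $B'$. We take $y=z_{B'}$
and add the same inequality with $B$ and $B'$ exchanged. This gives
$(r_B+r_{B'})\|z_B-z_{B'}\|\leq C_P(\tau_B+\tau_{B'})$, so
$\|z_B-z_{B'}\|\leq C_P/\gamma$. Thus, each point lies in at most
$C_P\gamma^{-n}$ of the balls $O_B$.

\textit{Step 3: Compare volumes.} Let $\mathcal B$ be a family of fat blocks whose
balls lie in a set of volume $V$. By Step 2,
$\sum_{\mathcal B}w_B^n\leq C_P\gamma^{-n}V$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_{B\in\mathcal B}w_B\leq C_P\gamma^{-1}V^{1/n}|\mathcal B|^{1-1/n}.
\end{equation}
We apply \eqref{eq:holder} to two families.
\begin{itemize}
\item The fat blocks with $\tau_B>\gamma^{-4}/N$. By Step 1, there are at most
$C_P\gamma^4N^n$ of them. Their balls lie in $[0,1]^n$. Since $4(1-1/n)\geq2$,
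they contribute at most $C_P\gamma N^{n-1}$.
\item The fat blocks with $\tau_B\leq\gamma^{-4}/N$. Each of their balls lies
within distance $\gamma^{-4}/N$ of an allocation of the menu. There are at most
$2(\gamma^6N)^n$ such allocations, so we may take $V=C\gamma^{2n}$. These blocks
also contribute at most $C_P\gamma N^{n-1}$.\qedhere
\end{itemize}
\end{proof}

\end{document}
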